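\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator{\Cov}{\mathbf{Cov}}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Ornstein--Zernike asymptotics for the stationary supercritical contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the contact process on $\Z^d$, in which infected sites recover at rate one and infect each of their neighbors at rate $\lambda$. Above the critical value $\lambda_c$, this process has a non-trivial stationary state, whose correlations are known to decay exponentially. We find their exact asymptotics for all $d \geq 2$ and all $\lambda > \lambda_c$. We show that the covariance between the sites $0$ and $x$ is asymptotic to $\Psi(x/|x|)|x|^{-(d-1)/2}e^{-m(x)}$, where $\Psi$ is positive and analytic and $m$ is an analytic, strictly convex norm. We also study the covariance between observations made at different times. It keeps its equal-time value until the time lag reaches a threshold proportional to $|x|$, and then drops with a Gaussian profile over a window of order $|x|^{1/2}$.
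\end{abstract}

{\small MSC: Primary 60K35; Secondary: 82C22, 60K05

Keywords: Contact process, upper invariant measure, Ornstein--Zernike asymptotics, quasi-stationarity}

\section{Introduction}

The contact process is an interacting particle system, introduced by Harris \cite{harris74}, that describes an infection spreading on a lattice. It is a basic example of a system with a phase transition out of equilibrium. Its dynamics are not reversible, and its non-trivial stationary state has no known explicit form.

In this article the lattice is $\Z^d$ with $d \geq 2$. Each infected site recovers at rate $1$, and transmits the infection to each of its $2d$ neighbors at rate $\lambda$. We identify a configuration with the set of its infected sites.

To build the process, we place recovery marks on the time line of each site according to a Poisson process of rate $1$, and arrows along each oriented edge according to a Poisson process of rate $\lambda$, all these processes being independent. Their natural filtration is $(\F_t, t \geq 0)$. An infection path moves forward in time, may follow arrows, and avoids recovery marks. For $A \subset \Z^d$, let $\xi^A_t$ be the set of sites $y$ such that an infection path leads from $A \times \{0\}$ to $(y,t)$. We set
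\[
  \tau^A := \inf\{t \geq 0 : \xi_t^A = \emptyset\}, \qquad h(A) := \P(\tau^A < \infty), \qquad h_0 := h(\{0\}),
\]
and we drop the superscript when $A = \{0\}$. The critical value $\lambda_c$ is the infimum of those $\lambda$ for which $h_0 < 1$. Throughout, we fix $\lambda > \lambda_c$.

The law of $\xi_t^{\Z^d}$ converges to the upper invariant measure $\nu$, and we write $(\eta_t, t \geq 0)$ for the stationary contact process with marginal $\nu$. We use the following standard facts, which can be found in \cite[Section I.1]{liggett}. The process is additive, meaning that $\xi^{A \cup B}_t = \xi_t^A \cup \xi_t^B$. It is self-dual, so that
\begin{equation}\label{duality}
  \P(\xi_t^A \cap B = \emptyset) = \P(\xi_t^B \cap A = \emptyset), \qquad \nu(\{\eta : \eta \cap A = \emptyset\}) = h(A).
\end{equation}
Finally, monotonicity and the Harris inequality give
\begin{equation}\label{harris}
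  h(A)h(B) \leq h(A \cup B) \leq \min\{h(A), h(B)\}.
\end{equation}

The main object of this article is the covariance
\[
  \Gamma(x,t) := \Cov\big(\ind{0 \in \eta_0}, \ind{x \in \eta_t}\big), \qquad x \in \Z^d, \ t \geq 0.
\]
It follows from the work of Bezuidenhout and Grimmett \cite{bg90} that $\P(t < \tau < \infty)$ decays exponentially, see \cite[Theorem I.2.30]{liggett}. By duality and the finite speed of propagation, there are then positive constants $c$ and $C$ such that
\begin{equation}\label{known}
  0 \leq \Gamma(x,t) \leq C e^{-c(|x| + t)},
\end{equation}
where $|\cdot|$ is the Euclidean norm. We refer to Fiocco and van Zwet \cite{fvz03} for decorrelation estimates of this type. To our knowledge, nothing sharper than \eqref{known} has been proved throughout the supercritical phase.

For systems in equilibrium, Ornstein and Zernike \cite{oz} predicted that away from criticality, correlations decay like an exponential multiplied by $|x|^{-(d-1)/2}$. This was proved for subcritical percolation by Campanino and Ioffe \cite{ci02}, and for the Ising model above its critical temperature by Campanino, Ioffe and Velenik \cite{civ03}. Ordered phases turned out to be harder. Bricmont and Fr\"ohlich \cite{bf85} treated the Ising model in dimension $d \geq 3$ at very low temperature. For finite connections in Bernoulli percolation in dimension $d \geq 3$, the whole supercritical phase was reached only recently, by Aoun and Khettabi \cite{ak26} and by Fribergh and Hammond \cite{fh26}. These results do not cover $\nu$, which is not given by an interaction potential and whose covariance $\Gamma(x,0) = h(\{0,x\}) - h_0^2$ is a difference of probabilities rather than a connection probability. Our goal is to establish the Ornstein--Zernike law for $\nu$, at every $\lambda > \lambda_c$.

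\subsection{The correlation length of the contact process}

The rate of decay of $\Gamma$ will be expressed in terms of the rare event that, at a late time, exactly one site is infected.

\begin{proposition}\label{prop:Lambda}
For all $k \in \R^d$, the limit
\begin{equation}\label{defLambda}
  \Lambda(k) := \lim_{n \to \infty} \frac{1}{n} \log \sum_{x \in \Z^d} e^{k \cdot x}\, \P(\xi_n = \{x\})
\end{equation}
exists. The function $\Lambda$ is even and real analytic, and its Hessian matrix $\Sigma(k)$ is positive definite for all $k$. Moreover, $\Lambda(0) < 0$ and $\Lambda(k)/|k| \to \infty$ as $|k| \to \infty$.
\end{proposition}

Consequently $\nabla \Lambda$ is an analytic diffeomorphism of $\R^d$. We denote its inverse by $\kappa$, and we let
\[
  I(v) := \sup_{k \in \R^d} \big(k \cdot v - \Lambda(k)\big) = \kappa(v) \cdot v - \Lambda(\kappa(v)).
\]
The set $\mathcal{K} := \{k : \Lambda(k) \leq 0\}$ is a symmetric convex body whose boundary is analytic and has positive curvature. Therefore
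\[
  m(x) := \max_{k \in \mathcal{K}} k \cdot x
\]
is a norm, which is analytic on $\R^d \setminus \{0\}$ and has a strictly convex unit ball. A probabilistic description of $\mathcal{K}$ is given in Remark~\ref{rem:K}. For $x \neq 0$, the maximum is attained at a unique point $k_x \in \partial \mathcal{K}$, which depends analytically on $x/|x|$. The vector $v_x := \nabla \Lambda(k_x)$ points in the direction of $x$, and we define $T_x > 0$ and $\sigma_x > 0$ by
\begin{equation}\label{defT}
  x = T_x v_x, \qquad \sigma_x^2 = \frac{T_x}{v_x \cdot \Sigma(k_x)^{-1} v_x}.
\end{equation}
Thus $T_x$ and $\sigma_x^2$ are both of order $|x|$.

\subsection{Asymptotics of the covariance}

For finite non-empty sets $A, B \subset \Z^d$, define
\[
  \Gamma_{A,B}(x,t) := \Cov\big(\ind{\eta_0 \cap A = \emptyset}, \ind{\eta_t \cap (x + B) = \emptyset}\big),
\]
so that $\Gamma = \Gamma_{\{0\},\{0\}}$. We write $f \sim g$ when $f/g$ tends to one. Our main result is the following.

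\begin{theorem}\label{thm:OZ}
Let $d \geq 2$ and $\lambda > \lambda_c$. There is a positive analytic function $\Psi$ on the unit sphere such that, as $|x| \to \infty$,
\[
  \Gamma(x,0) \sim \frac{\Psi(x/|x|)}{|x|^{(d-1)/2}}\, e^{-m(x)}.
\]
Moreover, to each finite non-empty set $A$ corresponds a positive analytic function $\alpha_A$ on $\R^d$ such that $\Gamma_{A,B}(x,0) \sim \alpha_A(k_x)\, \alpha_B(-k_x)\, \Gamma(x,0)$ as $|x| \to \infty$, for all such $A$ and $B$.
\end{theorem}

Up to an additive constant, every local function of $\eta$ is a finite linear combination of the functions $\ind{\eta \cap A = \emptyset}$. Theorem~\ref{thm:OZ} therefore determines the covariance of any two local functions up to $o(\Gamma(x,0))$, and $m$ is the inverse correlation length of $\nu$.

We can also describe how the covariance depends on the time lag. Let $\Phi$ be the standard normal distribution function, and let $\mathcal{V} := \{v \in \R^d : \Lambda(\kappa(v)) < 0\}$. This is a bounded open neighborhood of the origin, and for $x \neq 0$ we have $x/t \in \mathcal{V}$ exactly when $t > T_x$.

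\begin{theorem}\label{thm:time}
Let $d \geq 2$ and $\lambda > \lambda_c$. We have
\begin{equation}\label{cutoff}
  \lim_{|x| \to \infty} \, \sup_{t \geq 0} \bigg| \frac{\Gamma(x,t)}{\Gamma(x,0)} - \Phi\Big( \frac{T_x - t}{\sigma_x} \Big) \bigg| = 0.
\end{equation}
Furthermore, there is a positive continuous function $\Theta$ on $\mathcal{V}$ such that
\begin{equation}\label{inside}
  \Gamma(x,t) \sim \frac{\Theta(x/t)}{t^{d/2}}\, e^{-t I(x/t)} \qquad \text{as } t \to \infty,
\end{equation}
uniformly for $x/t$ in compact subsets of $\mathcal{V}$. In particular, $\Gamma(x,t) \sim \Theta(0)\, t^{-d/2} e^{\Lambda(0) t}$ for each fixed $x$.
\end{theorem}

Here is the reason for these results. By duality, $\Gamma(x,t)$ can be written as an integral over $s$ of the weight of the event that two independent infections, started from $0$ and from $x$, overlap at ages $s$ and $t+s$. The weight is small unless both infections are likely to die out afterwards. When $d \geq 2$, an infection that is going to die out cannot remain large for long, and it keeps returning to a single site. It therefore moves like a random walk that is killed at a constant rate. The two infections together form one such walk, which goes from $0$ to $x$ in time $T = t + 2s$ and has weight of order $T^{-d/2}e^{-TI(x/T)}$. As a function of $T$, this weight has a Gaussian peak of width $\sigma_x$ at $T_x$. Integrating over $T \geq t$ gives both theorems.

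The assumption $d \geq 2$ is used only in Proposition~\ref{prop:large}, and we make no claim when $d = 1$. The analogy with planar percolation \cite{cil10} suggests that the prefactor is different in that case.

In Section~\ref{sec:profile} we prove Proposition~\ref{prop:Lambda} and a limit theorem of Yaglom type for the infection seen from one of its sites. In Section~\ref{sec:cov} we deduce Theorems~\ref{thm:OZ} and~\ref{thm:time}. Apart from the facts recalled above, the only result on the contact process that we need is the block estimate of \cite{bg90}, stated in Section~\ref{sec:block}.

\section{Construction of the quasi-stationary profiles}\label{sec:profile}

We decompose the infection at the integer times at which it consists of a single site. As in the equilibrium theory \cite{ci02, civ03}, the main point is a mass gap: long pieces between two such times must be exponentially less likely than long infections. For the subcritical contact process, quasi-stationary limits were obtained by Sturm and Swart \cite{ss14}, who also look at the process from an infected site, and by Andjel, Ezanno, Groisman and Rolla \cite{aegr15}. Our proof of the gap combines a bound on large configurations with a minorization and a Harnack-type bound on small ones, in the spirit of the criteria of Champagnat and Villemonais \cite{cv23}.

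We denote by $K$ an arbitrary closed ball of $\R^d$ centered at the origin, and by $k$ a point of $K$. The positive constants $c$ and $C$ may change from line to line. Unless stated otherwise, they depend only on $d$, $\lambda$, $K$ and the initial sets under consideration.

\subsection{A bound on large configurations}

For an integer $a \geq 1$, we call $\mathbb{T} := \Z \times \{-5a, \dots, 5a\}^{d-1}$ a tube. The following lemma is a form of the fact that the process can survive inside a wide tube. We postpone its proof to Section~\ref{sec:block}.

\begin{lemma}\label{lem:tube}
There exist $a \geq 1$ and $c_1 > 0$ with the following property. For each $y \in \mathbb{T}$, there is a stopping time $S^y \in \{1, 2, \dots\} \cup \{\infty\}$ of the filtration generated by the marks and arrows inside $\mathbb{T}$, such that
\[
  \{S^y = \infty\} \subset \{\tau^{\{y\}} = \infty\} \qquad \text{and} \qquad \E\big( e^{c_1 S^y} \ind{S^y < \infty} \big) \leq 1.
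\]
\end{lemma}

We now run the classical restart argument (see \cite{durrett84}) in all translates of $\mathbb{T}$ at once.

\begin{proposition}\label{prop:large}
There exists $c_0 > 0$ such that
\[
  \E\bigg( \exp\Big( c_0 \sum_{n=0}^\infty |\xi_n|^{1/2} \Big) \ind{\tau < \infty} \bigg) \leq 1.
\]
\end{proposition}

\begin{proof}
Partition $\Z^d$ into translates of $\mathbb{T}$, and let $N_n$ be the number of these tubes that meet $\xi_n$. At each integer time $n \geq 0$, we start a trial in every tube that meets $\xi_n$ and in which no trial is running. The trial starts from the lexicographically first infected site of the tube. Its duration $S$ is the stopping time of Lemma~\ref{lem:tube}, translated to this site and to time $n$, and the trial is running during $[n, n+S)$.

Finitely many trials start at each time. We number them in order of their starting times, breaking ties by a fixed ordering of the tubes, and we call their durations $S_1, S_2, \dots$. Let $Y_i = e^{c_1 S_i}\ind{S_i < \infty}$, with $Y_i = 1$ if there is no $i$th trial. The event that the $i$th trial starts at time $n$ belongs to $\F_n$. On this event and conditionally on $\F_n$, the variable $Y_i$ depends only on the Poisson processes of its own tube after time $n$. The product $Y_1 \cdots Y_{i-1}$ depends only on those of the other tubes, because earlier trials in the same tube have already ended. Hence $\E(Y_1 \cdots Y_i) \leq \E(Y_1 \cdots Y_{i-1})$, and all these expectations are at most $1$.

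On $\{\tau < \infty\}$, there are finitely many trials and all have finite duration. At time $n$, a trial is running in every tube that meets $\xi_n$, so $\sum_n N_n \leq \sum_i S_i$. Fatou's lemma gives
\begin{equation}\label{tubes}
  \E\Big( e^{c_1 \sum_n N_n} \ind{\tau < \infty} \Big) \leq 1.
\end{equation}
The same bound holds for the number $N_n'$ defined with tubes parallel to the second coordinate axis. Two tubes with different directions share at most $\ell^d$ sites, where $\ell = 10a+1$. Therefore $|\xi_n| \leq \ell^d N_n N_n'$, and so $|\xi_n|^{1/2} \leq \ell^{d/2}(N_n + N_n')/2$. The result, with $c_0 = c_1 \ell^{-d/2}$, follows from \eqref{tubes} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Returns to a single site}

For a finite set $A$ and $t \geq 0$, define
\[
  w_k(A) := \sum_{y \in A} e^{k \cdot y}, \qquad W_k(A) := w_k(A)\, h(A)^{1/2}, \qquad u_t(k) := \E\big( W_k(\xi_t) \big).
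\]

\begin{lemma}\label{lem:weights}
There exists $\beta > 0$ such that for all $k \in K$, $t \geq 0$ and finite $A$,
\begin{align}
  \E\big( w_k(\xi_t^A)^2 \big) &\leq e^{2\beta t} w_k(A)^2, \label{w1} \\
  \E\big( W_k(\xi_t^A) \big) &\leq e^{\beta t}\, W_k(A), \label{w2} \\
  \E\big( W_k(\xi_t^A) \big) &\leq w_k(A)\, u_t(k). \label{w3}
\end{align}
In particular, $u_{t+s}(k) \leq e^{\beta s} u_t(k)$ for all $s, t \geq 0$.
\end{lemma}

\begin{proof}
Recoveries decrease $w_k$. An infection transmitted from $y \in A$ increases $w_k(A)$ by at most $e^{|k|}e^{k \cdot y} \leq e^{|k|} w_k(A)$. Hence the generator applied to $w_k^2$ is at most $2d\lambda e^{|k|}(2 + e^{|k|})\, w_k^2$, which gives \eqref{w1}. Since $\E(h(\xi_t^A)) = h(A)$, the bound \eqref{w2} follows from the Cauchy--Schwarz inequality. By additivity and because $h$ is decreasing, $W_k(\xi_t^A) \leq \sum_{y \in A} W_k(\xi_t^{\{y\}})$. This gives \eqref{w3} by translation invariance. The last claim is \eqref{w2} combined with the Markov property at time $t$.
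\end{proof}

Let $R := \inf\{n \in \{1, 2, \dots\} : |\xi_n| = 1\}$. When $R < \infty$, we write $\xi_R = \{X\}$. For integers $n \geq 1$, set
\[
  u_n^*(k) := \E\big( W_k(\xi_n) \ind{R \geq n} \big).
\]

\begin{proposition}\label{prop:gap}
There exists $\delta > 0$ such that $u_n^*(k) \leq C e^{-\delta n} u_n(k)$ for all $k \in K$ and $n \geq 1$.
\end{proposition}

\begin{proof}
Choose an integer $L$ such that $c_0 \sqrt{L}/4 \geq \beta + 2 + 2d\lambda$. Let $N_j$ now denote the number of integers $i \in \{0, \dots, j-1\}$ with $|\xi_i| \leq L$, and let $\mathcal{E} = \{N_{n-1} < (n-1)/2\}$. The Markov property and Proposition~\ref{prop:large} give
\[
  \E\big( h(\xi_n) \mathbf{1}_{\mathcal{E}} \big) = \P(\mathcal{E}, \tau < \infty) \leq e^{-c_0 \sqrt{L}(n-1)/2}.
\]
The origin may stay infected without transmitting the infection, so $u_n(k) \geq h_0^{1/2} e^{-(1 + 2d\lambda)n}$. Using the Cauchy--Schwarz inequality and \eqref{w1}, we obtain
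\begin{equation}\label{gap1}
  \E\big( W_k(\xi_n) \mathbf{1}_{\mathcal{E}} \big) \leq e^{\beta n - c_0 \sqrt{L}(n-1)/4} \leq C e^{-n} u_n(k).
\end{equation}

To treat the complement of $\mathcal{E}$, let $\Q$ be the probability measure with density $W_k(\xi_n)/u_n(k)$ with respect to $\P$. Under $\Q$, the sets $\xi_0, \dots, \xi_n$ are non-empty. If $y \in A$ and $|A| \leq L$, then
\[
  \P(\xi_1^A = \{y\}) \geq q_0 := e^{-2d\lambda L - 1}(1 - e^{-1})^{L-1},
\]
since it suffices that during $[0,1]$ no arrow starts from $A$, and that $y$ is the only site of $A$ without a recovery mark. For $0 \leq j \leq n-1$, on the event that $\xi_j = A$ with $1 \leq |A| \leq L$, Lemma~\ref{lem:weights} thus gives
\begin{align*}
  \Q\big( |\xi_{j+1}| = 1 \,\big|\, \F_j \big)
  &= \frac{\sum_y \P(\xi_1^A = \{y\})\, e^{k \cdot y}\, u_{n-j-1}(k)}{\E\big( W_k(\xi^A_{n-j}) \big)} \\
  &\geq \frac{q_0\, w_k(A)\, u_{n-j-1}(k)}{w_k(A)\, u_{n-j}(k)} \geq q_0 e^{-\beta} =: q.
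\end{align*}
It follows that $\big( (1-q)^{-N_j} \ind{R > j},\, 0 \leq j \leq n-1 \big)$ is a $\Q$-supermartingale started from $1$. Hence $\Q(R \geq n, \mathcal{E}^c) \leq (1-q)^{(n-1)/2}$. Multiplying by $u_n(k)$ and adding \eqref{gap1} completes the proof.
\end{proof}

For $z \in \C^d$, let
\[
  p_n(z) := \sum_{x} e^{z \cdot x}\, \P(\xi_n = \{x\}).
\]
The Markov property gives $p_{n+n'}(k) \geq p_n(k)p_{n'}(k)$, and we have $e^{-(1+2d\lambda)n} \leq p_n(k) \leq e^{\beta n}$. By Fekete's lemma, the limit \eqref{defLambda} exists and is finite, and $p_n(k) \leq e^{n\Lambda(k)}$. The function $\Lambda$ is even by symmetry. It is convex, hence continuous, as a limit of convex functions.

\begin{corollary}\label{cor:gap}
For all $k \in K$, $t \geq 0$ and $n \geq 1$,
\[
  u_t(k) \leq C e^{t\Lambda(k)} \qquad \text{and} \qquad u_n^*(k) \leq C e^{n(\Lambda(k) - \delta)}.
\]
\end{corollary}

\begin{proof}
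Decomposing according to the last integer time $n - j \leq n-1$ at which a single site is infected, we get $u_n(k) = \sum_{j=1}^n p_{n-j}(k) u_j^*(k)$. Writing $\bar u_n = e^{-n\Lambda(k)}u_n(k)$, Proposition~\ref{prop:gap} yields
\[
  \bar u_n \leq C \sum_{j=1}^n e^{-\delta j}\, \bar u_j.
\]
Choose $j_0$ such that $C\sum_{j > j_0} e^{-\delta j} \leq 1/2$. The terms with $j \leq j_0$ are bounded uniformly on $K$ by \eqref{w2}. Therefore $\max_{j \leq n} \bar u_j \leq C' + \frac12 \max_{j \leq n} \bar u_j$ for a constant $C'$, and $\bar u_n \leq 2C'$. The two bounds now follow from Lemma~\ref{lem:weights} and Proposition~\ref{prop:gap}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Lambda}}

Define
\[
  F_n(z) := \E\big( e^{z \cdot X} \ind{R = n} \big), \qquad F(s,z) := \sum_{n \geq 1} F_n(z) s^n.
\]
If $\re z = k$, then by Corollary~\ref{cor:gap},
\begin{equation}\label{Fbound}
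  |F_n(z)| \leq F_n(k) \leq h_0^{-1/2} u_n^*(k) \leq C e^{n(\Lambda(k) - \delta)}.
\end{equation}
Thus $F$ is holomorphic in the region where $\re z$ lies in the interior of $K$ and $|s| < e^{\delta - \Lambda(\re z)}$. Decomposing according to the successive integer times at which a single site is infected gives the renewal identity
\begin{equation}\label{renewal}
  \sum_{n \geq 0} p_n(z) s^n = \sum_{j \geq 0} F(s,z)^j = \frac{1}{1 - F(s,z)}
\end{equation}
for small $|s|$. When $z = k$ is real, the first equality holds for all $s \geq 0$, so the first series converges exactly when $F(s,k) < 1$. Its radius of convergence is $e^{-\Lambda(k)}$, and $F(\cdot,k)$ is finite and continuous near that point. Hence
\begin{equation}\label{root}
  F(e^{-\Lambda(k)}, k) = 1.
\end{equation}
Since $\partial_s F > 0$ at this point and $K$ is arbitrary, the implicit function theorem shows that $\Lambda$ is real analytic on $\R^d$.

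By \eqref{root}, the formula $\tilde{\P}_k(R = n, X = x) = e^{k \cdot x - n\Lambda(k)}\,\P(R = n, X = x)$ defines a probability measure. It charges every point $(1,x)$, because $\P(\xi_1 = \{x\}) > 0$ for all $x$. Differentiating \eqref{root} twice, we find for $y \in \R^d \setminus \{0\}$ that
\[
  y \cdot \Sigma(k) y = \frac{\tilde{\E}_k\big( (y \cdot (X - R\, \nabla\Lambda(k)))^2 \big)}{\tilde{\E}_k(R)} > 0.
\]
Next, $F(1,0) = \P(R < \infty) < 1$, so \eqref{root} forces $\Lambda(0) < 0$. Finally, for every $x \in \Z^d$ we have $\Lambda(k) \geq \log p_1(k) \geq k \cdot x + \log \P(\xi_1 = \{x\})$, which shows that $\Lambda(k)/|k| \to \infty$. \qed

\begin{remark}\label{rem:K}
By \eqref{root}, we have $\mathcal{K} = \{k \in \R^d : \E(e^{k \cdot X}\ind{R < \infty}) \leq 1\}$. The correlation length of $\nu$ is thus determined by the position of the infection at its first return to a single site.
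\end{remark}

\subsection{Convergence of the profiles}

Let $\mathfrak{U}$ be the collection of finite subsets of $\Z^d$ that contain the origin. Let $\mathbb{B}$ be the Banach space of functions $f : \mathfrak{U} \to \C$ for which $\|f\| := \sum_{U} |f(U)|\, h(U)^{1/2}$ is finite. We record the infection seen from one of its sites by means of the profile
\[
  M_t^A(z)(U) := \sum_{y \in \Z^d} e^{z \cdot y}\, \P(\xi_t^A = y + U), \qquad U \in \mathfrak{U},
\]
and we write $M_t = M_t^{\{0\}}$. The map $z \mapsto M_t^A(z)$ is entire with values in $\mathbb{B}$. If $\re z = k$, then by \eqref{w3} and Corollary~\ref{cor:gap},
\begin{equation}\label{Mbound}
  \|M_t^A(z)\| \leq \|M_t^A(k)\| = \E\big( W_k(\xi_t^A) \big) \leq C w_k(A)\, e^{t\Lambda(k)},
\end{equation}
where $C$ does not depend on $A$. From now on we write $z = k + i\theta$, and for $r \in (0, \pi)$ we set
\[
  \Omega_r := \{z : k \in K,\ |\theta| \leq r\}, \qquad \Omega_r' := \{z : k \in K,\ \theta \in [-\pi,\pi]^d,\ |\theta| \geq r\}.
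\]
As $K$ is arbitrary, the previous estimates may always be applied with a larger ball. By a holomorphic function on $\Omega_r$, we mean one that is holomorphic in a neighborhood of this set.

\begin{proposition}\label{prop:profile}
There exist $r_0 > 0$, a holomorphic extension of $\Lambda$ to $\Omega_{r_0}$, and holomorphic functions $\mu : \Omega_{r_0} \to \mathbb{B}$ and $\alpha_A : \Omega_{r_0} \to \C$, indexed by the finite non-empty sets $A$, with the following properties. For each $A$ and each $r \in (0, r_0]$, there are $\eps > 0$ and $C$ such that for all $t \geq 0$,
\begin{align}
  \big\| e^{-t\Lambda(z)} M_t^A(z) - \alpha_A(z)\mu(z) \big\| &\leq C e^{-\eps t} && \text{if } z \in \Omega_r, \label{near} \\
  \|M_t^A(z)\| &\leq C e^{t(\Lambda(k) - \eps)} && \text{if } z \in \Omega_r'. \label{far}
\end{align}
We have $\alpha_{\{0\}} = 1$. For real $k$, we have $\alpha_A(k) > 0$, $\mu(k) \geq 0$ and $\mu(k)(\{0\}) > 0$.
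\end{proposition}

By \eqref{near}, the values of $\mu$ and $\alpha_A$ at real points do not depend on $K$. They therefore define real analytic functions on $\R^d$.

\begin{proof}
We first estimate $p_n(z)$. For $|\omega| < e^{\delta}$, let
\[
  \Delta(\omega, z) := 1 - F(e^{-\Lambda(k)}\omega, z) = 1 - \tilde{\E}_k\big( \omega^R e^{i\theta \cdot X} \big).
\]
Recall that $\tilde{\P}_k$ charges every point $(1,x)$. Hence, if $|\omega| \leq 1$ and $\theta \in [-\pi,\pi]^d$, then $\Delta$ vanishes only when $\omega = 1$ and $\theta = 0$. This zero is simple, so $\Delta(\omega,k)/(1-\omega)$ is continuous and non-zero on $\{|\omega| \leq 1\} \times K$. By compactness, there is $\delta_1 \in (0,\delta)$ such that $1$ is the only zero of $\Delta(\cdot,k)$ in the disc $\{|\omega| \leq e^{\delta_1}\}$, for all $k \in K$.

By Rouch\'e's theorem, if $r_0$ is small and $z \in \Omega_{r_0}$, then $\Delta(\cdot,z)$ has exactly one zero in this disc, and $|\Delta|$ is bounded below on the boundary circle. We also take $r_0$ so small that $\Lambda$ extends holomorphically to $\Omega_{r_0}$ with $|\Lambda(z) - \Lambda(k)| \leq \delta_1/2$. The identity \eqref{root} persists for complex $z$, so the zero is $e^{\Lambda(k) - \Lambda(z)}$. Applying the residue theorem to \eqref{renewal}, we get
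\begin{equation}\label{pnear}
  e^{-n\Lambda(z)} p_n(z) = \rho(z) + O(e^{-\delta_1 n/2}), \qquad \rho(z) := \Big( \sum_{j \geq 1} j F_j(z) e^{-j\Lambda(z)} \Big)^{-1},
\end{equation}
uniformly on $\Omega_{r_0}$. For $z \in \Omega_r'$, the function $\Delta(\cdot,z)$ has no zero in the closed unit disc. By compactness, there is $\delta_2 \in (0,\delta)$ such that $|\Delta|$ is bounded below on $\{|\omega| \leq e^{\delta_2}\} \times \Omega_r'$. Cauchy's inequality then gives
\begin{equation}\label{pfar}
  |p_n(z)| \leq C e^{n(\Lambda(k) - \delta_2)}, \qquad z \in \Omega_r'.
\end{equation}

We now turn to $M_t$. Let $M_t^*(z)(U) := \sum_y e^{z \cdot y}\,\P(\xi_t = y + U, R > t)$. For $t \geq 1$, the Markov property at time $\lfloor t \rfloor$ and \eqref{w2} give $\|M_t^*(z)\| \leq e^{\beta} u^*_{\lfloor t \rfloor}(k)$. Hence, for all $t \geq 0$,
\begin{equation}\label{Mstar}
  \|M_t^*(z)\| \leq C e^{t(\Lambda(k) - \delta)}.
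\end{equation}
Decomposing according to the last integer time $n \leq t$ at which a single site is infected, we have
\[
  M_t(z) = \sum_{n=0}^{\lfloor t \rfloor} p_n(z) M^*_{t-n}(z).
\]
With \eqref{pfar} and \eqref{Mstar}, this proves \eqref{far} for $A = \{0\}$. With \eqref{pnear} and \eqref{Mstar}, it gives
\[
  \big\| e^{-t\Lambda(z)} M_t(z) - \mu_t(z) \big\| \leq C e^{-\delta_1 t/2}, \qquad z \in \Omega_{r_0},
\]
where $t \mapsto \mu_t$ is the function of period $1$ defined by
\[
  \mu_t(z) := \rho(z) \sum_{j \geq 0} e^{-(j+t)\Lambda(z)} M^*_{j+t}(z), \qquad 0 \leq t < 1.
\]
The functions $\mu_t$ are holomorphic and bounded uniformly in $t$. For real $k$, we have $\mu_0(k) \geq 0$ and $\mu_0(k)(\{0\}) = \rho(k) > 0$.

Next, we consider other initial sets. If $A = \{y\}$, then $M_t^A(z) = e^{z \cdot y}M_t(z)$, and we set $\alpha_A(z) = e^{z \cdot y}$. If $|A| \geq 2$, define $F_n^A$ and $M_t^{A,*}$ like $F_n$ and $M_t^*$, but for the process started from $A$. The Markov property at time $1$ gives
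\[
  \P(\xi_1 = A)\, F_n^A(k) \leq F_{n+1}(k), \qquad \P(\xi_1 = A)\, \|M_t^{A,*}(k)\| \leq \|M^*_{t+1}(k)\|.
\]
As $\P(\xi_1 = A) > 0$, the bounds \eqref{Fbound} and \eqref{Mstar} also hold for $F_n^A$ and $M_t^{A,*}$. Decomposing according to the first integer time at which a single site is infected, we have
\[
  M_t^A(z) = M_t^{A,*}(z) + \sum_{n=1}^{\lfloor t \rfloor} F_n^A(z) M_{t-n}(z).
\]
This gives \eqref{far}. It also gives \eqref{near} with $\mu_t$ in place of $\mu$, and with $\alpha_A(z) := \sum_{n \geq 1} F_n^A(z)e^{-n\Lambda(z)}$, which is positive at real points.

It remains to show that $\mu_t$ does not depend on $t$. Let $k$ be real and let $s, t \geq 0$. For all integers $n \geq 0$,
\[
  M_{s+t+n}(k) = \sum_{A \neq \emptyset} \P(\xi_s = A)\, M^A_{t+n}(k).
\]
We multiply by $e^{-(s+t+n)\Lambda(k)}$ and let $n \to \infty$. Dominated convergence applies by \eqref{Mbound} and \eqref{w1}, and we obtain
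\[
  \mu_{s+t}(k) = \chi(s)\, \mu_t(k), \qquad \text{where } \chi(s) := e^{-s\Lambda(k)} \sum_{A \neq \emptyset} \P(\xi_s = A)\, \alpha_A(k) \in (0,\infty).
\]
Since $\mu_{ns}(k) = \chi(s)^n \mu_0(k)$ is bounded in $n$ and $\mu_0(k) \neq 0$, we have $\chi(s) \leq 1$. Since $\mu_1 = \mu_0$, we have $\chi(s)\chi(1-s) = 1$ for $s \in [0,1]$. Hence $\chi = 1$ on $[0,1]$, and $\mu_t(k) = \mu_0(k)$ for all $t$. The identity theorem extends this equality to $\Omega_{r_0}$, and we take $\mu = \mu_0$.
\end{proof}

\section{Asymptotics of the covariance}\label{sec:cov}

We first express the covariance through two independent copies of the process in Section~\ref{sec:formula}. In Section~\ref{sec:llt}, we estimate the integrand of this formula by means of Proposition~\ref{prop:profile}. Theorems~\ref{thm:OZ} and~\ref{thm:time} then follow from Laplace's method, in the way that Ney and Spitzer \cite{ns66} obtain the asymptotics of the Green function of a random walk from a local limit theorem. Section~\ref{sec:block} contains the proof of Lemma~\ref{lem:tube}.

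\subsection{A formula for the covariance}\label{sec:formula}

For $U \in \mathfrak{U}$, define
\[
  \phi(U) := h(U \setminus \{0\}) - h(U) + \lambda \sum_{y \sim 0} \big( h(U) - h(U \cup \{y\}) \big),
\]
where the sum is over the neighbors of the origin. By \eqref{harris},
\begin{equation}\label{phibound}
  0 \leq \phi(U) \leq (h_0^{-1} + 2d\lambda)\, h(U), \qquad \phi(\{0\}) \geq 1 - h_0 > 0.
\end{equation}
For finite sets $A$ and $B$, let
\[
  D(A,B) := \sum_{y \in A \cap B} \phi\big( (A \cup B) - y \big),
\]
where $U - y$ is the translate of $U$ by $-y$. Let $\tilde\xi$ be an independent copy of $\xi$. For given finite non-empty sets $A$ and $B$, we write
\[
  G_{s,s'}(x) := \E\big( D(\xi_s^A, x + \tilde\xi_{s'}^B) \big).
\]
The next lemma is the dual form of the usual representation of a covariance as the time integral of a carr\'e du champ.

\begin{lemma}\label{lem:formula}
For all $x \in \Z^d$ and $t \geq 0$, we have $\Gamma_{A,B}(x,t) = \int_0^\infty G_{s,t+s}(x) \, \dd s$.
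\end{lemma}

\begin{proof}
On finite sets, the generator of the contact process is $\mathcal{L}f(U) = \sum_{y \in U} \mathcal{L}_y f(U)$, where
\[
  \mathcal{L}_y f(U) = f(U \setminus \{y\}) - f(U) + \lambda \sum_{y' \sim y} \big( f(U \cup \{y'\}) - f(U) \big),
\]
and we have $\mathcal{L}h = 0$. We apply the generator of the pair $(\xi, \tilde\xi)$ to the function $(A,B) \mapsto h(U)$, where $U = A \cup B$. A site $y$ that belongs to exactly one of $A$ and $B$ contributes $\mathcal{L}_y h(U)$. If $y \in A \cap B$, then a recovery in one copy leaves $U$ unchanged, while both copies transmit the infection. Such a site contributes
\[
  2\lambda \sum_{y' \sim y} \big( h(U \cup \{y'\}) - h(U) \big) = \mathcal{L}_y h(U) - \phi(U - y).
\]
The total is therefore $\mathcal{L}h(U) - D(A,B) = -D(A,B)$. As $h$ is bounded, $D$ is non-negative and the pair does not explode, Dynkin's formula gives
\[
  h(A \cup B) - \E\big( h(\xi_T^A \cup \tilde\xi_T^B) \big) = \int_0^T \E\big( D(\xi_s^A, \tilde\xi_s^B) \big) \, \dd s.
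\]
By martingale convergence, $h(\xi_T^A) = \P(\tau^A < \infty \,|\, \F_T)$ tends almost surely to $\ind{\tau^A < \infty}$, and likewise for $\tilde\xi$. Using \eqref{harris}, we see that $h(\xi_T^A \cup \tilde\xi_T^B)$ tends to the indicator that both copies die out. Thus, for all finite $A$ and $B$,
\begin{equation}\label{equaltime}
  h(A \cup B) - h(A)h(B) = \int_0^\infty \E\big( D(\xi_s^A, \tilde\xi_s^B) \big) \, \dd s.
\end{equation}
Finally, let $B' = x + \tilde\xi_t^B$. By \eqref{duality} and the identity $\E(h(B')) = h(B)$, we have
\[
  \Gamma_{A,B}(x,t) = \E\big( h(A \cup B') - h(A)h(B') \big).
\]
The lemma follows from \eqref{equaltime} and the Markov property of $\tilde\xi$ at time $t$.
\end{proof}

\subsection{A local limit estimate}\label{sec:llt}

By \eqref{harris} and \eqref{phibound}, we have $\phi(U \cup U') \leq C h(U)^{1/2}h(U')^{1/2}$. Hence
\[
  \langle f, f' \rangle := \sum_{U, U' \in \mathfrak{U}} f(U) f'(U')\, \phi(U \cup U')
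\]
is a bounded bilinear form on $\mathbb{B}$. A site $y$ belongs to $A' \cap (x + B')$ exactly when $y \in A'$ and $x = y - y'$ for some $y' \in B'$. Therefore, for all finite $A'$ and $B'$,
\[
  \sum_x e^{z \cdot x} D(A', x + B') = \sum_{y \in A'} \sum_{y' \in B'} e^{z \cdot (y - y')}\, \phi\big( (A' - y) \cup (B' - y') \big).
\]
Taking expectations and using the independence of the two copies, we obtain
\begin{equation}\label{transform}
  \sum_x e^{z \cdot x}\, G_{s,s'}(x) = \big\langle M_s^A(z), M_{s'}^B(-z) \big\rangle,
\end{equation}
the series being absolutely convergent. Since $G_{s,s'} \geq 0$ and $\Lambda$ is even, it follows from \eqref{Mbound} that
\begin{equation}\label{apriori}
  G_{s,s'}(x) \leq C e^{(s+s')\Lambda(k) - k \cdot x} \qquad \text{for all } k \in K.
\end{equation}

For $s \geq 0$, define
\begin{align*}
  g_s(z) &:= \big\langle e^{-s\Lambda(z)} M_s^A(z),\, \alpha_B(-z)\mu(-z) \big\rangle, \\
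  g_\infty(z) &:= \alpha_A(z)\, \alpha_B(-z)\, \big\langle \mu(z), \mu(-z) \big\rangle.
\end{align*}
By \eqref{near}, the functions $g_s$ are uniformly bounded on $\Omega_{r_0}$ and converge uniformly to $g_\infty$ as $s \to \infty$. Applying this with a larger ball and using Cauchy's inequality, we see that they are also uniformly Lipschitz on $\Omega_r$ for small $r$. For real $k$, we have $g_s(k) \geq 0$, and $g_\infty(k) > 0$ because $\phi(\{0\}) > 0$ and $\mu(\pm k)(\{0\}) > 0$.

\begin{lemma}\label{lem:llt}
Let $0 \leq s \leq s'$, $T = s + s'$ and $k = \kappa(x/T)$. As $T \to \infty$,
\[
  G_{s,s'}(x) = \frac{e^{-T I(x/T)}}{(2\pi T)^{d/2} \sqrt{\det \Sigma(k)}}\, \big( g_s(k) + o(1) \big),
\]
uniformly in $s$, $s'$ and $x$ such that $k \in K$.
\end{lemma}

\begin{proof}
Because $\Sigma$ is positive definite, we may fix $r$ so small that $\re \Lambda(z) \leq \Lambda(k) - c|\theta|^2$ on $\Omega_r$. By \eqref{transform} and Fourier inversion,
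\[
  G_{s,s'}(x) = \frac{1}{(2\pi)^d} \int_{[-\pi,\pi]^d} e^{-z \cdot x}\, \big\langle M_s^A(z), M_{s'}^B(-z) \big\rangle \, \dd\theta, \qquad z = k + i\theta.
\]
Note that $s' \geq T/2$ and $T\Lambda(k) - k \cdot x = -TI(x/T)$. By \eqref{Mbound} and \eqref{far}, the region $|\theta| \geq r$ contributes $O(e^{-TI(x/T) - \eps T/2})$. For $|\theta| \leq r$, we use \eqref{near}, the symmetry $\Lambda(-z) = \Lambda(z)$ and the relation $x = T\nabla\Lambda(k)$ to write the integrand as
\[
  e^{-TI(x/T)} \exp\Big( T\big( \Lambda(k + i\theta) - \Lambda(k) - i\theta \cdot \nabla\Lambda(k) \big) \Big) \big( g_s(k + i\theta) + O(e^{-\eps T/2}) \big).
\]
Substitute $\theta = \theta'/\sqrt{T}$. The middle factor is bounded in modulus by $e^{-c|\theta'|^2}$. For bounded $\theta'$, it equals $e^{-\theta' \cdot \Sigma(k)\theta'/2} + o(1)$, and the last factor equals $g_s(k) + o(1)$, uniformly in $k$ and $s$. Computing the Gaussian integral gives the result.
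\end{proof}

\subsection{Proof of Theorem~\ref{thm:OZ}}

Let $J(T) := TI(x/T)$ and $\kappa_T := \kappa(x/T)$. Differentiation gives
\begin{equation}\label{Jder}
  J'(T) = -\Lambda(\kappa_T), \qquad J''(T) = T^{-3}\, x \cdot \Sigma(\kappa_T)^{-1} x.
\end{equation}
For $x \neq 0$, we have $\kappa_{T_x} = k_x$ by \eqref{defT}, so
\[
  J(T_x) = m(x), \qquad J'(T_x) = 0, \qquad J''(T_x) = \sigma_x^{-2}.
\]
The vector $v_x$ stays in a compact subset of $\R^d \setminus \{0\}$. For $T \in [T_x/2, 2T_x]$, it follows that $\kappa_T$ stays in a fixed ball $K$, that $c|x|^{-1} \leq J''(T) \leq C|x|^{-1}$, and that $|J'''(T)| \leq C|x|^{-2}$. Writing $T = T_x + \sigma_x w$, we thus have on this interval
\begin{equation}\label{Jquad}
  J(T) \geq m(x) + cw^2, \qquad J(T) = m(x) + \frac{w^2}{2} + O\big( |w|^3 |x|^{-1/2} \big).
\end{equation}

By Lemma~\ref{lem:formula} and the substitution $T = t + 2s$,
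\begin{equation}\label{Tint}
  \Gamma_{A,B}(x,t) = \frac12 \int_t^\infty G_{(T-t)/2,\,(T+t)/2}(x) \, \dd T.
\end{equation}
For $T_1 \in \{T_x/2, 2T_x\}$, the bound \eqref{apriori} with $k = \kappa_{T_1}$ shows that the integrand is at most
\[
  C \exp\big( -J(T_1) - (T - T_1)J'(T_1) \big).
\]
We have $J(T_1) \geq m(x) + c|x|$, $J'(T_x/2) \leq -c$ and $J'(2T_x) \geq c$. Hence the values of $T$ outside $[T_x/2, 2T_x]$ contribute $O(e^{-m(x) - c|x|})$ to \eqref{Tint}, uniformly in $t$.

Inside this interval we use Lemma~\ref{lem:llt}. By \eqref{Jquad}, the integrand is at most $C T_x^{-d/2}e^{-m(x) - cw^2}$. The values $T \in [t, t + |x|^{1/4}]$ correspond to an interval of $w$ of length $O(|x|^{-1/4})$, so their contribution is $o(\sigma_x T_x^{-d/2}e^{-m(x)})$. For $T > t + |x|^{1/4}$ and bounded $w$, we have $\kappa_T = k_x + o(1)$ and $g_{(T-t)/2}(\kappa_T) = g_\infty(k_x) + o(1)$. The integrand then equals
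\[
  \frac{e^{-m(x) - w^2/2}}{(2\pi T_x)^{d/2}\sqrt{\det\Sigma(k_x)}}\, \big( g_\infty(k_x) + o(1) \big).
\]
We integrate over $w \geq (t - T_x)/\sigma_x$, and recall that $g_\infty$ is positive and continuous on $\partial\mathcal{K}$. As $|x| \to \infty$, we get
\begin{equation}\label{master}
  \Gamma_{A,B}(x,t) = \frac{g_\infty(k_x)\, \sigma_x\, e^{-m(x)}}{2(2\pi)^{(d-1)/2}\, T_x^{d/2} \sqrt{\det\Sigma(k_x)}} \bigg( \Phi\Big( \frac{T_x - t}{\sigma_x} \Big) + o(1) \bigg),
\end{equation}
uniformly in $t \geq 0$. When $t = 0$, the last factor tends to $1$. In view of \eqref{defT} and the definition of $g_\infty$, this proves both claims of Theorem~\ref{thm:OZ}, with
\[
  \Psi(x/|x|) = \frac{\langle \mu(k_x), \mu(-k_x) \rangle\, |v_x|^{(d-1)/2}}{2(2\pi)^{(d-1)/2} \sqrt{\big( v_x \cdot \Sigma(k_x)^{-1}v_x \big) \det\Sigma(k_x)}}.
\]
This function is positive and analytic. \qed

\subsection{Proof of Theorem~\ref{thm:time}}

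Take $A = B = \{0\}$. Dividing \eqref{master} by the same formula with $t = 0$ gives \eqref{cutoff}.

Now let $v = x/t$ range over a compact subset of $\mathcal{V}$, and let $k = \kappa(v)$, so that $\Lambda(k) \leq -c$. The vector $x/(t+2s)$ is bounded uniformly in $s \geq 0$, so Lemma~\ref{lem:llt} applies to $G_{s,t+s}(x)$ for all $s \geq 0$. The definition of $I$ gives
\[
  J(t + 2s) \geq k \cdot x - (t + 2s)\Lambda(k) = J(t) - 2s\Lambda(k),
\]
and by \eqref{Jder}, the two sides differ by $O(s^2/t)$. Therefore, for large $t$, the quantity $t^{d/2}e^{J(t)}G_{s,t+s}(x)$ is at most $Ce^{-2cs}$, and for bounded $s$ it equals
\[
  \frac{e^{2s\Lambda(k)}\, g_s(k)}{(2\pi)^{d/2}\sqrt{\det\Sigma(k)}} + o(1).
\]
By Lemma~\ref{lem:formula}, we conclude that $t^{d/2}e^{tI(v)}\Gamma(x,t) = \Theta(v) + o(1)$ uniformly, where
\[
  \Theta(v) := \frac{1}{(2\pi)^{d/2}\sqrt{\det\Sigma(k)}} \int_0^\infty e^{2s\Lambda(k)}\, g_s(k) \, \dd s.
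\]
The function $\Theta$ is continuous by dominated convergence. It is positive because $g_s(k) \geq 0$ and $g_s(k) \to g_\infty(k) > 0$. This proves \eqref{inside}. The last claim follows because $I$ is smooth and even with $I(0) = -\Lambda(0)$, so that $tI(x/t) = -t\Lambda(0) + O(1/t)$ for fixed $x$. \qed

\subsection{Block estimates}\label{sec:block}

We now prove Lemma~\ref{lem:tube}. The argument is the usual comparison with oriented percolation, carried out inside the tube. It starts from the following result of Bezuidenhout and Grimmett \cite{bg90}, in the form given in \cite[Theorem I.2.12 and Proposition I.2.22]{liggett}. Spatial intervals are understood as subsets of $\Z$.

\begin{proposition}\label{prop:BG}
Let $\lambda > \lambda_c$ and $\eps > 0$. There exist integers $n_0 < a$ and a number $b > 0$ such that, with $Q = [-n_0,n_0]^d$, the following event has probability at least $1 - \eps$ for every $(y,s) \in [-a,a]^d \times [0,b]$. There is a point
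\[
  (y',s') \in [a,3a] \times [-a,a]^{d-1} \times [5b,6b]
\]
such that every point of $(y' + Q) \times \{s'\}$ is reached from $(y + Q) \times \{s\}$ by an infection path contained in $[-5a,5a]^d \times [0,6b]$.
\end{proposition}

By symmetry, the same holds with $[-3a,-a]$ in place of $[a,3a]$. We call these two events the right and left extensions from $(y,s)$.

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
Choose $\eps$ such that $3(2\eps)^{1/48} \leq 1/2$, and let $n_0$, $a$ and $b$ be given by Proposition~\ref{prop:BG}. Let $(\zeta_t, t \geq 0)$ be the contact process started from $Q$ that uses only the paths inside $\mathbb{T}$. Let $e_1$ be the first coordinate vector.

A node is a pair $\pi = (j,l)$ of integers with $l \geq 0$ and $j + l$ even. Its successors are $(j \pm 1, l+1)$, and its box is
\[
  \big( 2aje_1 + [-5a,5a]^d \big) \times [5bl, 5bl + 6b].
\]
Let $s_\pi$ be the first time $s \in [5bl, 5bl + b]$ at which $\zeta_s$ contains $y + Q$ for some $y \in 2aje_1 + [-a,a]^d$, with $s_\pi = \infty$ if there is no such time. Let $y_\pi$ be the lexicographically first such $y$. We call $\pi$ bad if $s_\pi < \infty$ and at least one of the two extensions from $(y_\pi, s_\pi)$, translated to the box of $\pi$, fails. If $s_\pi < \infty$ and $\pi$ is not bad, then $s_{\pi'} < \infty$ for both successors $\pi'$ of $\pi$.

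We claim that $N$ given nodes with pairwise disjoint boxes are all bad with probability at most $(2\eps)^N$. To see this, order them by increasing $s_\pi$, breaking ties in a fixed way, and let $s_{(i)}$ be the $i$th of these times. It is a stopping time. Let $\mathcal{E}_i$ be the event that $s_{(i)} < \infty$ and the first $i$ nodes are bad, with $\mathcal{E}_0$ the sure event. On $\{s_{(i)} < \infty\}$, the identities and starting points of the first $i$ nodes are $\F_{s_{(i)}}$-measurable. Conditionally on $\F_{s_{(i)}}$, the event that the $i$th node is bad has probability at most $2\eps$, and it depends only on the Poisson processes in its own box after time $s_{(i)}$. The event $\mathcal{E}_{i-1}$ depends only on those in the other boxes. By the strong Markov property, $\P(\mathcal{E}_i) \leq 2\eps\, \P(\mathcal{E}_{i-1})$, which proves the claim.

Let $\mathcal{C}$ be the smallest set of nodes that contains $(0,0)$, and that contains both successors of each of its nodes that is not bad. Then $s_\pi < \infty$ for all $\pi \in \mathcal{C}$. Let $H$ be the supremum of the second coordinates of the nodes in $\mathcal{C}$. If $H = \infty$, then $\zeta$ survives. To bound the probability that $l \leq H < \infty$, we use the contour argument of \cite[Section 10]{durrett84}. Place a closed $\ell^1$-ball of radius $1$ around each node of $\mathcal{C}$. The outer boundary of the union of these diamonds is a circuit through $(0,-1)$, made of $N \geq \max\{l,4\}$ diagonal edges, and there are at most $3^N$ such circuits with $N$ edges. Half of the edges of the circuit are upper edges of diamonds of $\mathcal{C}$. The center of such a diamond is bad, since one of its successors is not in $\mathcal{C}$. The circuit therefore determines at least $N/4$ bad nodes. At least $N/48$ of them have the same residues of $j$ modulo $6$ and of $l$ modulo $2$, and their boxes are pairwise disjoint. By the claim,
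\begin{equation}\label{peierls}
  \P(l \leq H < \infty) \leq \sum_{N \geq \max\{l,4\}} 3^N (2\eps)^{N/48} \leq 2^{1 - \max\{l,4\}}.
\end{equation}

Finally, let $y \in \mathbb{T}$. By translation, we may assume that the first coordinate of $y$ is $0$, which leaves finitely many sites. For each of them, with probability at least some $q_1 > 0$, every point of $Q \times \{1\}$ is reached from $(y,0)$ by a path inside $\mathbb{T}$. If this fails, set $S^y = 1$. Otherwise, run the construction above from time $1$, and set $S^y = 1 + \lceil 5bH + 6b \rceil$, which is infinite when $H = \infty$. The event $\{H \leq l\}$ is determined by the construction during its first $5bl + 6b$ units of time, so $S^y$ is a stopping time for the Poisson processes inside $\mathbb{T}$. Clearly $S^y = \infty$ implies $\tau^{\{y\}} = \infty$. By \eqref{peierls}, we have $\P(S^y < \infty) \leq 1 - 7q_1/8$, and $\P(n < S^y < \infty)$ decays exponentially in $n$. By dominated convergence, $\E(e^{c_1 S^y}\ind{S^y < \infty}) \leq 1$ for all sufficiently small $c_1 > 0$.
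\end{proof}

\end{document}
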